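\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\tC}{\widetilde C}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tor}{tor}
\DeclareMathOperator{\Stab}{Stab}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Exact quasisymmetry without Euclidean symmetry}
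\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each $N\ge2$, we construct real-analytic magnetic fields on solid tori in $\R^3$ which vanish nowhere, have nested flux surfaces, and are exactly quasisymmetric in the strong sense, although their group of Euclidean symmetries is the dihedral group of order $2N$. First-order guiding-center motion in these fields is completely integrable for every magnetic moment. This settles the question of Burby, Kallinikos and MacKay whether such ``Kovalevskaya examples'' exist. The fields include deformations of the Hopf field on tori of any aspect ratio, figure-eight stellarators, and tubes of every torus knot type. They are not magnetohydrostatic, so the Garren--Boozer conjecture for scalar-pressure equilibria remains open. Our result shows that any proof of it must use force balance.
\end{abstract}

\maketitle
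\tableofcontents

\section{Introduction}

This article constructs magnetic fields which confine guiding centers by means of an exact continuous symmetry, even though no continuous group of rigid motions preserves them. On a solid torus $\Omega\subset\R^3$, we look for vector fields $B,u$ and a function $\Psi$, constant on $\pa\Omega$, such that
\begin{equation}\label{eq:qs}
 \diver B=\diver u=0,\qquad B\times u=\nabla\Psi,\qquad
 u\times\curl B=\nabla(u\cdot B).
\end{equation}
Here, $B$ is the magnetic field, which is not allowed to vanish, and $\Psi$ is the \emph{flux function}. Its level sets should be nested tori that shrink to a closed field line, the \emph{magnetic axis}. The vector field $u$ is called a \emph{quasisymmetry} of $B$, or a \emph{strong} quasisymmetry when it has to be distinguished from the weaker notion recalled below.

Nested flux surfaces confine field lines, but they do not confine particles, which drift across the field. In an axisymmetric field, the drift is controlled by the conservation of angular momentum. The system \eqref{eq:qs} says precisely that guiding centers have a conservation law of the same kind, and it is a main design principle for stellarators. Every axisymmetric field solves it, with $u$ the generator of the rotations. The system is overdetermined, however, and to our knowledge no toroidal solution without a continuous Euclidean symmetry has been found since the notion appeared in 1983. Burby, Kallinikos and MacKay \cite{BKM} asked whether every quasisymmetry is a Killing field, or whether there are ``Kovalevskaya'' examples, so named after the integrable top without axial symmetry. A uniform field is preserved by every area-preserving flow of the perpendicular plane, so the substance of the question concerns fields with compact flux surfaces and no Killing symmetry.

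We show that such fields exist. They are given by an explicit formula in terms of a solution of the third Painlev\'e equation and its moving frame.

\subsection{Guiding centers and their symmetries}

We write $g$ for the Euclidean metric, $\vol$ for its volume form, and $b=B/|B|$. A guiding center of mass $m$, charge $e$ and magnetic moment $\mu\ge0$ is described by its position in $\Omega$ and its parallel momentum $p\in\R$. Its \emph{first-order motion} \cite{Littlejohn,BKM} is the Hamiltonian system given by
\begin{equation}\label{eq:gc}
 H=\frac{p^2}{2m}+\mu|B|,\qquad \varpi=-e\,i_B\vol-d(p\,b^\flat).
\end{equation}
The form $\varpi$ is symplectic where $e|B|+p\,b\cdot\curl b\ne0$. A vector field $u$ on $\Omega$ preserves $H$ and $\varpi$ for every $\mu$ if and only if
\begin{equation}\label{eq:lie}
 \cL_u|B|=0,\qquad \cL_u(i_B\vol)=0,\qquad \cL_ub^\flat=0.
\end{equation}
For solenoidal $B$, these conditions are equivalent to \eqref{eq:qs}, with $\Psi$ defined at least locally \cite[Section 4]{BKM}.

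To see the overdetermination, parametrize $\Omega$ by a map $X$ in such a way that $u$ is a coordinate field. The direction of $B$, the form $b^\flat$ and the volume form are then given by functions of the other two coordinates. Once these are chosen, four of the six components of $X^*g$ are prescribed, whereas $X$ has only three components.

As in \cite{GLT}, we count isometries that reverse the field among its symmetries. Thus, $\Stab_\pm(\Omega,B)$ is the group of Euclidean isometries $\Phi$ with $\Phi(\Omega)=\Omega$ and $\Phi_*B=\pm B$.

\subsection{Historical comments}

Grad \cite{Grad} doubted that smooth toroidal solutions of the magnetohydrostatic (MHS) equations
\begin{equation}\label{eq:mhs}
 \curl B\times B=\nabla P,\qquad \diver B=0
\end{equation}
could have nested pressure surfaces in the absence of symmetry. His conjecture was recently disproved by G\'omez-Serrano, Liehr and Taylor \cite{GLT}, and by Landreman \cite{Landreman}, whose examples are explicit and include fields with magnetic shear. Counterexamples are now known with any number of field periods \cite{Issan}, with trivial symmetry group \cite{dLS}, and of any knot type \cite{EPP}. There are also nonsymmetric vacuum fields with nested surfaces \cite{Lopez,Sengupta}, and anisotropic equilibria in which some drift contours are found numerically to be closed \cite{BSDF}. These works settle the existence of nonsymmetric flux surfaces. They do not provide a conservation law for guiding centers.

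Quasisymmetry was introduced by Boozer \cite{Boozer} and turned into a design method by N\"uhrenberg and Zille \cite{NZ}. Garren and Boozer \cite{GB} found that its expansion about the magnetic axis becomes overdetermined at third order. This led to the conjecture that an exactly quasisymmetric solution of \eqref{eq:mhs} on a solid torus is axisymmetric. Numerical optimization reaches very small errors \cite{LP}, but the available theorems point toward rigidity. Plunk and Helander \cite{PH} excluded nontrivial quasisymmetric first-order perturbations of the axisymmetric vacuum field. Dai, Zhang and Wu \cite{DZW} obtained nonlinear obstructions to deforming a circular axis. Peralta-Salas and Slobodeanu \cite{PSS} proved symmetry for analytic isodynamic equilibria.

The formulation \eqref{eq:lie}, which separates quasisymmetry from force balance, is due to Burby and Qin \cite{BQ} and to Burby, Kallinikos and MacKay \cite{BKM}. The latter authors showed that $\cL_ug$ lies at each point in a two-dimensional space of symmetric tensors, and left open whether it must vanish. The problem was taken up again in \cite{BKMPP}, where the admissible generators $u$ are studied.

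The closest positive results concern \emph{weak} quasisymmetry \cite{RHB,BKM2}, in which the last vector equation of \eqref{eq:qs} is replaced by the scalar condition $u\cdot\nabla|B|=0$. This removes the overdetermination, and it gives an approximate conservation law for \eqref{eq:gc} in place of an exact one. Rodr\'iguez, Sengupta and Bhattacharjee \cite{RSB} solved the weak problem to all orders about the axis. Sato \cite{Sato}, following \cite{SQPD}, found exact weakly quasisymmetric fields in asymmetric tori. His fields have no rotational transform, and their quasisymmetry is not tangent to the toroidal flux surfaces. We refer to \cite{Jacobson} for a comparison of the two notions. In another direction, Constantin, Drivas and Ginsberg \cite{CDG} obtained nearly quasisymmetric equilibria sustained by a small force.

\subsection{The main results}

Let $\T=\R/2\pi\Z$ and
\[
 Q_r=\{y\in\C:|y|\le r\}\times\T,
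\]
with coordinates $(y,\varphi)$. Given an embedding $X:Q_r\to\R^3$, we regard $\psi=|y|^2$ as a function on $X(Q_r)$. We set
\[
 r_2=\infty,\qquad r_N=\frac4{N^2-4}\Bigl(\frac{N-2}{N+2}\Bigr)^{N/4}\quad(N\ge3).
\]

\begin{theorem}[Quasisymmetric fields with a finite symmetry group]\label{thm:main}
Fix an integer $N\ge2$, a radius $0<r<r_N$, and a positive real-analytic function $f$ on $[0,r^2]$, with primitive $F$. There exist $\eps_0>0$, embeddings $X_\eps:Q_r\to\R^3$, and nowhere vanishing solenoidal fields $B_\eps$ on $\Omega_\eps=X_\eps(Q_r)$, real-analytic jointly in the point and in $\eps\in(-\eps_0,\eps_0)$, such that the following hold for $0<\eps<\eps_0$.
\begin{enumerate}
\item \textup{(Nested flux surfaces).} The field lines of $B_\eps$ are the curves
\[
 \varphi\longmapsto X_\eps\bigl(e^{-iN\varphi/2}y_0,\varphi\bigr),\qquad |y_0|\le r.
\]
In particular, $B_\eps$ is tangent to the nested tori on which $\psi$ is constant, and $\{y=0\}$ is a magnetic axis.
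\item \textup{(Exact quasisymmetry).} The field $u=(X_\eps)_*\pa_\varphi$ satisfies \eqref{eq:qs} and \eqref{eq:lie}, with $\Psi=-\frac N4F(\psi)$. The tensor $\cL_ug$ is nonzero at every point.
\item \textup{(Exact stabilizer).} The group $\Stab_\pm(\Omega_\eps,B_\eps)$ is dihedral of order $2N$ and preserves orientation. No nonzero Killing field commutes with $B_\eps$, even on a small open set.
\item \textup{(A nontrivial family).} The limit $(\Omega_0,B_0)$ is axisymmetric. Members with different $\eps>0$ are not related by a similarity of $\R^3$ and a rescaling of the field.
\end{enumerate}
\end{theorem}

The orbits of $u$ in Theorem~\ref{thm:main} do not link the axis. In the usual terminology, the fields are therefore \emph{quasi-axisymmetric}, with $N$ field periods and rotational transform $N/2$. The domain does not become thin as $\eps\to0$. For $N=2$, it converges to a round torus of aspect ratio $\sqrt{1+r^2}/r$, which can be any number greater than one. With $f(\psi)=(1+\psi)^{-2}$, the limiting field is then the Hopf field \cite{Kamchatnov}, whose lines are the circles of the Hopf fibration.

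The same formula gives examples that are far from every axisymmetric solid torus. Those in part (2) below have the shape of Spitzer's original stellarator \cite{Spitzer}.

\begin{theorem}[Knotted and figure-eight axes]\label{thm:far}
In each of the following cases, there are $r>0$, an analytic embedding of $Q_r$, and a nowhere vanishing analytic solenoidal field on its image with properties \textup{(1)--(3)} of Theorem~\ref{thm:main}, for any prescribed $f$.
\begin{enumerate}
\item The axis is a $(q,N)$ torus knot, where $2\le q<N$ are any coprime integers.
\item We have $N=2$, the axis is unknotted and as close as we wish to a planar figure eight, and the ratio of its largest to its smallest curvature is as large as we wish.
\end{enumerate}
\end{theorem}

The consequence for particles is the following.

\begin{corollary}[Confinement]\label{cor:gc}
For each of these fields and every $\mu\ge0$, the system \eqref{eq:gc} is completely integrable, with second integral
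\begin{equation}\label{eq:K}
 K=\tfrac N4\,e\,F(\psi)+p\,u\cdot b.
\end{equation}
Moreover, there are constants $c_0,C_0>0$, depending only on the field, with the following property. Suppose that a guiding center has $\ell:=\sqrt{mH}/|e|\le c_0$ and starts in $\{\psi<r^2-C_0\ell\}$. Then it remains in $\Omega$ for all time, and $\psi$ never differs from its initial value by more than $C_0\ell$.
\end{corollary}

Two limitations should be stated. First, our fields have closed lines and no shear. Second, like the question of \cite{BKM} that they answer, they concern the magnetic field and not the plasma pressure. They do not satisfy \eqref{eq:mhs}, as we verify in Section~\ref{ss:force}, so we do not decide the Garren--Boozer conjecture for MHS equilibria. The theorems show that the overdetermination of \eqref{eq:qs} does not by itself force symmetry, and that the rigidity near a circular axis found in \cite{PH,DZW} depends on force balance.

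\subsection{Strategy of the proof}

By \eqref{eq:lie}, the metric $X^*g$ may depend on $\varphi$ only through its conformal class on the planes perpendicular to $B$. We construct flat metrics in which this dependence consists of a single Fourier mode. There are three steps.

\textbf{The direction of the field.} We take $b$ to be a harmonic map $t:\C\to S^2$ whose energy density is radial, although the map itself is not equivariant under all rotations. A rotation of $\C$ changes only the phase of the Hopf differential of $t$. This is the source of the hidden symmetry. Such maps, which are governed by the third Painlev\'e equation, arise as Gauss maps of Smyth's surfaces of constant mean curvature \cite{Smyth,BI}.

\textbf{The position map.} We deform $t$ while fixing its Hopf differential, and let $Y$ be the angular velocity of its moving frame. The idea of producing an immersion by differentiating a frame with respect to a parameter is due to Sym \cite{Sym} and, in this generality, to Fokas and Gelfand \cite{FG}. The new step is to attach a straight line to each point of the surface $Y$, and so obtain a map $X$ of three variables. The lines are chosen so that the phase of the Hopf differential drops out of $t\cdot dX$, of the Jacobian, and of the equations of the field lines. Since the frame is defined on all of $\C$, the map $X$ is automatically periodic in $\varphi$.

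\textbf{The geometry of the axis.} The deformation defines a radial Jacobi field $v$, and the magnetic axis lies over a circle on which $v$ vanishes. Its curvature and torsion are elementary functions of $\varphi$. As in \cite{GLT}, we read off the symmetry group from data on the axis. We prove embeddedness near two explicit solutions, one of which gives a round circle and the other a figure eight.

None of the theory of harmonic maps or of integrable systems is used in the proofs.

\subsection{Outline of the paper}

Section~\ref{sec:frames} constructs the frames and their variation. In Section~\ref{sec:field}, we define the position map and the magnetic field, and we verify quasisymmetry. Section~\ref{sec:axis} determines the stabilizer. In Section~\ref{sec:embed}, we prove embeddedness and deduce Theorems~\ref{thm:main} and~\ref{thm:far}. Section~\ref{sec:gc} contains the proof of Corollary~\ref{cor:gc} and the discussion of force balance.

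\section{A family of moving frames}\label{sec:frames}

Throughout, $q$ and $k$ are positive integers, and
\[
 N=q+k,\qquad n=N/2.
\]
We use the coordinates $\xi=x+i\varphi$ on the cylinder $\R\times\T$, and we put $w=e^\xi$ and $\varrho=|w|^2=e^{2x}$. A prime denotes $d/dx$. The standard basis of $\R^3$ is $e_1,e_2,e_3$, and the dot product is extended bilinearly to $\C^3$.

\subsection{The radial equations}

We start from the system
\begin{equation}\label{eq:ode}
 A'=\Gamma A,\qquad C'=(N-\Gamma)C,\qquad \Gamma'=C^2-A^2.
\end{equation}
It is convenient to set $G=\Gamma-n$. Then
\begin{equation}\label{eq:G}
 G'=C^2-A^2,\qquad G''=NG'-2G(A^2+C^2).
\end{equation}

\begin{lemma}\label{lem:ode}
For $a>0$ and $c\in\R$, the system \eqref{eq:ode} has a unique solution on $\R$ of the form
\begin{equation}\label{eq:ACform}
 A=a\,e^{qx+h},\qquad C=c\,e^{kx-h},\qquad \Gamma=q+2\varrho\,h_\varrho,
\end{equation}
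where $h$ is an analytic function of $\varrho\in[0,\infty)$ that vanishes at $\varrho=0$. The function $h$ is jointly analytic in $(\varrho,a,c)$ and even in $c$.
\end{lemma}

\begin{proof}
The first two equations of \eqref{eq:ode} hold for every $h$, and the third becomes
\[
 4(\varrho h_\varrho)_\varrho=\Xi(\varrho,h):=c^2\varrho^{k-1}e^{-2h}-a^2\varrho^{q-1}e^{2h}.
\]
This equation determines the Taylor coefficients of $h$ recursively, which gives uniqueness and evenness in $c$. For existence, we write it as
\[
 h(\varrho)=\frac\varrho4\int_0^1\log(1/s)\,\Xi\bigl(s\varrho,h(s\varrho)\bigr)\,ds.
\]
Let $(a,c)$ range over a ball in $\C^2$ and let $\varrho$ range over a sufficiently small complex disk. The right-hand side is then a contraction on the holomorphic functions of $(\varrho,a,c)$ that are bounded by one. The fixed point is real for real arguments, and it solves \eqref{eq:ode} near $x=-\infty$. By \eqref{eq:ode},
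\[
 (A^2+C^2+G^2)'=N(A^2+C^2),
\]
so the solution continues to all $x\in\R$. It depends analytically on $(a,c)$, and $h$ is recovered from $dh/dx=\Gamma-q$.
\end{proof}

By \eqref{eq:ACform}, we have
\begin{equation}\label{eq:AC}
 AC=ac\,e^{Nx}.
\end{equation}
When $c>0$, the function $\rho=\frac12\log(A/C)$ satisfies $\rho'=G$ and $\rho''=-2ac\,e^{Nx}\sinh2\rho$. This is the radial sinh-Gordon equation, a case of the third Painlev\'e equation.

\subsection{The frames}

We write a positively oriented orthonormal frame $(n_1,n_2,t)$ of $\R^3$ as a pair $(E,t)$ with $E=n_1+in_2$. Then $t\times E=-iE$, and every real vector $V$ satisfies
\[
 V=(V\cdot t)\,t+\Re\bigl(\overline{V\cdot E}\,E\bigr).
\]
For a moving frame, the forms $\alpha=dt\cdot E$ and $\gamma=dn_1\cdot n_2$ satisfy
\begin{equation}\label{eq:frame}
 dt=\Re(\bar\alpha E),\qquad dE=-\alpha\,t-i\gamma E.
\end{equation}
Conversely, given a complex form $\alpha$ and a real form $\gamma$ on a simply connected surface, \eqref{eq:frame} can be solved if and only if
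\begin{equation}\label{eq:MC}
 d\alpha+i\gamma\wedge\alpha=0,\qquad d\gamma=-\tfrac i2\,\alpha\wedge\bar\alpha.
\end{equation}
The solution is unique up to a constant rotation. We set $\tC=e^{-iN\varphi}C$ and choose
\begin{equation}\label{eq:alpha}
 \alpha=A\,d\xi+\tC\,d\bar\xi,\qquad \gamma=\Gamma\,d\varphi.
\end{equation}
The first two equations of \eqref{eq:ode} give
\begin{equation}\label{eq:cov}
 dA+i\gamma A=\Gamma A\,d\xi,\qquad d\tC+i\gamma\tC=(N-\Gamma)\tC\,d\bar\xi,
\end{equation}
which implies the first equation of \eqref{eq:MC}. Since $\frac i2\alpha\wedge\bar\alpha=(A^2-C^2)\,dx\wedge d\varphi$, the second is the last equation of \eqref{eq:ode}.

\begin{lemma}\label{lem:frame}
There is a unique frame $(E,t)$ on $\R\times\T$ that solves \eqref{eq:frame} with the forms \eqref{eq:alpha} and satisfies $(e^{iq\varphi}E,t)\to(e_1+ie_2,e_3)$ as $x\to-\infty$. The frame $(e^{iq\varphi}E,t)$ is analytic in $(w,a,c)$, including at $w=0$.
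\end{lemma}

\begin{proof}
Replacing $E$ by $\widehat E=e^{iq\varphi}E$ replaces $\alpha$ and $\gamma$ by
\begin{equation}\label{eq:hat}
 \begin{aligned}
 \widehat\alpha&=e^{iq\varphi}\alpha=ae^hw^{q-1}dw+ce^{-h}\bar w^{k-1}d\bar w,\\
 \widehat\gamma&=\gamma-q\,d\varphi=2h_\varrho\Im(\bar w\,dw).
 \end{aligned}
\end{equation}
These forms are analytic on all of $\C$. They satisfy \eqref{eq:MC} for $w\ne0$, and hence everywhere. We solve \eqref{eq:frame} on $\C$ with the prescribed value at $w=0$. Integration along rays shows that the solution is analytic in $(w,a,c)$. Since $q$ is an integer, $E=e^{-iq\varphi}\widehat E$ is well defined on $\R\times\T$.
\end{proof}

\subsection{Varying the frame}

We replace $(a,c)$ by $(ae^s,ce^{-s})$ and denote the derivative at $s=0$ by a dot. Put $v=\dot A/A=1+\dot h$. From \eqref{eq:ACform} and \eqref{eq:ode}, we obtain
\begin{equation}\label{eq:v}
 \dot A=vA,\qquad \dot C=-vC,\qquad \dot\Gamma=v',\qquad v''=-2(A^2+C^2)\,v.
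\end{equation}
The function $v$ depends on $x$ alone and tends to $1$ as $x\to-\infty$. Its zeros are therefore simple.

Since the frame remains orthonormal, there is a unique real vector $Y$ such that
\[
 \dot t=Y\times t,\qquad \dot E=Y\times E.
\]
By Lemma~\ref{lem:frame}, $Y$ is an analytic function of $(w,a,c)$.

\begin{lemma}\label{lem:Y}
The differential of $Y$ is given by
\begin{equation}\label{eq:dY}
 dY\cdot t=v'\,d\varphi,\qquad dY\cdot E=iv\,(A\,d\xi-\tC\,d\bar\xi).
\end{equation}
\end{lemma}

\begin{proof}
We differentiate $\alpha=dt\cdot E$ and $\gamma=dn_1\cdot n_2$ in $s$. The terms in which $Y$ is not differentiated cancel, because $V\mapsto Y\times V$ is skew. Hence,
\[
 \dot\alpha=(dY\times t)\cdot E=-i\,dY\cdot E,\qquad
 \dot\gamma=(dY\times n_1)\cdot n_2=dY\cdot t.
\]
The claim follows from \eqref{eq:alpha} and \eqref{eq:v}.
\end{proof}

\section{The position map and the magnetic field}\label{sec:field}

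\subsection{The position map}

On an interval of $x$ where $G\ne0$, we introduce a third real variable $\tau$ and set
\[
 \sigma=-\frac vG,\qquad \beta=\sigma(x)+i\tau,\qquad \lambda=i\bigl(A\beta+\tC\bar\beta\bigr).
\]
We define
\begin{equation}\label{eq:X}
 X(x,\tau,\varphi)=Y+G\tau\,t+\Re(\bar\lambda E).
\end{equation}
The whole construction rests on the following identity.

\begin{proposition}\label{prop:dX}
Let $\Theta=d\beta+n\beta\,d\xi$. The components $\omega=dX\cdot t$ and $\vartheta=dX\cdot E$ are
\begin{equation}\label{eq:dX}
 \omega=G\,(d\tau-\sigma'd\varphi),\qquad \vartheta=i\bigl(A\Theta+\tC\bar\Theta\bigr).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:frame},
\[
 d\Re(\bar\lambda E)=\Re\bigl(\overline{(d\lambda+i\gamma\lambda)}\,E\bigr)-\Re(\bar\lambda\alpha)\,t.
\]
It follows that
\begin{align}
 \vartheta&=dY\cdot E+G\tau\,\alpha+d\lambda+i\gamma\lambda,\label{eq:theta1}\\
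 \omega&=dY\cdot t+d(G\tau)-\Re(\bar\lambda\alpha).\label{eq:omega1}
\end{align}

We begin with $\vartheta$. Using \eqref{eq:dY} and $v=-G\sigma$, we find
\[
 dY\cdot E+G\tau\,\alpha=-iAG\beta\,d\xi+i\tC G\bar\beta\,d\bar\xi.
\]
From \eqref{eq:cov}, we have
\[
 d\lambda+i\gamma\lambda=iA\,(d\beta+\Gamma\beta\,d\xi)+i\tC\,\bigl(d\bar\beta+(N-\Gamma)\bar\beta\,d\bar\xi\bigr).
\]
We add these identities. Since $\Gamma-G=n$ and $N-\Gamma+G=n$, the sum is $i(A\Theta+\tC\bar\Theta)$.

For $\omega$, we expand
\[
 \bar\lambda\alpha=-i\Bigl[A^2\bar\beta\,d\xi+C^2\beta\,d\bar\xi+2A\Re\bigl(\tC\bar\beta\,d\bar\xi\bigr)\Bigr].
\]
The last term in the bracket is real, so it does not contribute to $\Re(\bar\lambda\alpha)$. Thus,
\[
 \Re(\bar\lambda\alpha)=(A^2-C^2)\Im(\bar\beta\,d\xi)=-G'(\sigma\,d\varphi-\tau\,dx).
\]
Substituting this and \eqref{eq:dY} into \eqref{eq:omega1} gives $\omega=G\,d\tau+(v'+G'\sigma)\,d\varphi$. Finally, $v'+G'\sigma=-G\sigma'$.
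\end{proof}

We now compute the Jacobian. With $D=\sigma'+n\sigma$, we have
\[
 \Re\Theta=D\,dx-n\tau\,d\varphi,\qquad \Im\Theta=d\tau+n\tau\,dx+n\sigma\,d\varphi,
\]
while \eqref{eq:dX} gives
\begin{equation}\label{eq:area}
 \Re\vartheta\wedge\Im\vartheta=(A^2-C^2)\,\Re\Theta\wedge\Im\Theta.
\end{equation}
Therefore,
\begin{equation}\label{eq:jac}
 X^*\vol=\Re\vartheta\wedge\Im\vartheta\wedge\omega
 =-G\,(A^2-C^2)\,(D^2+n^2\tau^2)\,dx\wedge d\tau\wedge d\varphi.
\end{equation}

\subsection{Flux coordinates}

We call an open interval $I$ \emph{admissible} if it contains a zero $x_*$ of $v$ and
\begin{equation}\label{eq:adm}
 G\ne0,\qquad A>|C|,\qquad D\ne0\qquad\text{on }I.
\end{equation}
At a zero of $v$ where $G\neq0$, we have $D=-v'/G\ne0$. Hence, a zero of $v$ at which the first two conditions hold always lies in an admissible interval.

Let $I$ be admissible. By \eqref{eq:jac}, $X$ is a local diffeomorphism on $I\times\R\times\T$. We introduce
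\[
 y=y_1+iy_2=e^{nx}\beta,\qquad \psi=|y|^2.
\]
The function $y_1=e^{nx}\sigma$ depends only on $x$. It vanishes at $x_*$ and has derivative $e^{nx}D\ne0$. Thus, $(y,\varphi)$ are analytic coordinates, and they cover $Q_r$ whenever $[-r,r]\subset y_1(I)$. From now on, we regard $X$ as a map on such a set $Q_r$. The vector field $\pa_\varphi$ is the same in both coordinate systems, and
\begin{equation}\label{eq:eta}
 \eta:=e^{nx}\Theta=dy+iny\,d\varphi.
\end{equation}
Using \eqref{eq:dX} and \eqref{eq:AC}, we obtain
\begin{equation}\label{eq:metric}
 X^*g=\omega^2+|\vartheta|^2
 =\omega^2+e^{-Nx}(A^2+C^2)\,|\eta|^2+2ac\,\Re\bigl(e^{iN\varphi}\eta^2\bigr),
\end{equation}
where the products are symmetric. The forms $\omega$ and $\eta$ are invariant under $\pa_\varphi$. Only the last term of \eqref{eq:metric} is not.

\subsection{The magnetic field}

Suppose that $X$ is injective on $Q_r$, and put $\Omega=X(Q_r)$. Given a positive analytic function $f$ with primitive $F$, we define
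\begin{equation}\label{eq:B}
 B\circ X=f(\psi)\,\frac{e^{Nx}}{A^2-C^2}\;t,\qquad u=X_*\pa_\varphi.
\end{equation}

\begin{proposition}\label{prop:qs}
The field $B$ is analytic, solenoidal and nowhere zero. Its lines are the curves on which $e^{in\varphi}y$ is constant. The pair $(B,u)$ satisfies \eqref{eq:qs} and \eqref{eq:lie}, with $\Psi=-\frac N4F(\psi)$. If $c\ne0$, then $\cL_ug$ vanishes nowhere.
\end{proposition}

\begin{proof}
We have $b\circ X=t$, so that
\[
 X^*b^\flat=\omega,\qquad X^*(i_b\vol)=\Re\vartheta\wedge\Im\vartheta.
\]
Since $A>|C|$, the kernel of $\vartheta$ is that of $\eta=e^{-in\varphi}d(e^{in\varphi}y)$. This identifies the field lines. By \eqref{eq:area} and \eqref{eq:eta},
\begin{equation}\label{eq:flux}
 X^*(i_B\vol)=f(\psi)\,\Re\eta\wedge\Im\eta
 =f(\psi)\Bigl(dy_1\wedge dy_2+\frac N4\,d\psi\wedge d\varphi\Bigr).
\end{equation}
This form is closed, so $\diver B=0$.

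The function $|B|\circ X$, the form $\omega$, and the forms \eqref{eq:flux} and \eqref{eq:jac} all have coefficients independent of $\varphi$. This gives \eqref{eq:lie} and $\diver u=0$. Contracting \eqref{eq:flux} with $\pa_\varphi$ gives $B\times u=-\frac N4f(\psi)\nabla\psi$. Since $B^\flat=|B|b^\flat$, we also have $\cL_uB^\flat=0$. By Cartan's formula, this is the last equation of \eqref{eq:qs}.

Finally, \eqref{eq:metric} gives
\[
 X^*(\cL_ug)=-2Nac\,\Im\bigl(e^{iN\varphi}\eta^2\bigr).
\]
For $c\ne0$, this tensor vanishes nowhere, because $\Re\eta$ and $\Im\eta$ are linearly independent.
\end{proof}

\section{The magnetic axis and the stabilizer}\label{sec:axis}

In this section, we assume that $c>0$ and that $x_*$ lies in an admissible interval.

\subsection{Curvature and torsion}

The magnetic axis $\{y=0\}$ is given by $x=x_*$ and $\tau=0$. There $\beta=0$, so \eqref{eq:X} and \eqref{eq:dY} show that the axis is the curve
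\begin{equation}\label{eq:axis}
 \Lambda(\varphi)=Y(x_*,\varphi),\qquad \pa_\varphi\Lambda=v'(x_*)\,t(x_*,\varphi).
\end{equation}
In particular, $\varphi$ is proportional to arclength.

\begin{lemma}\label{lem:axis}
Let $\Delta=A^2+C^2-2AC\cos N\varphi$, with all functions of $x$ evaluated at $x_*$. The curvature and the torsion of $\Lambda$ are
\begin{equation}\label{eq:kt}
 \kappa=\frac{\sqrt\Delta}{|v'|},\qquad \tor=\frac1{v'}\Bigl(G+n\,\frac{A^2-C^2}{\Delta}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
We have $\alpha(\pa_\varphi)=i(A-\tC)=\sqrt\Delta\,e^{i\chi}$ for a real function $\chi$ of $\varphi$. By \eqref{eq:frame}, $\pa_\varphi t=\sqrt\Delta\,\nu$, where $\nu=\Re(e^{-i\chi}E)$ is a unit vector. This gives the curvature. By \eqref{eq:frame} again,
\[
 \pa_\varphi\nu\cdot(t\times\nu)=\Gamma+\pa_\varphi\chi,
\]
and the torsion is this quantity divided by $v'$. It remains to note that
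\[
 \pa_\varphi\chi=N\Re\frac{\tC}{A-\tC}=n\Bigl(\frac{A^2-C^2}\Delta-1\Bigr).\qedhere
\]
\end{proof}

Since $A>C>0$, the curvature is positive and has minimal period $2\pi/N$, with
\begin{equation}\label{eq:ratio}
 \frac{\max\kappa}{\min\kappa}=\frac{A+C}{A-C}\bigg|_{x=x_*}.
\end{equation}
The torsion is a function of the curvature, and it does not vanish identically.

\subsection{Computing the stabilizer}

Suppose again that $X$ is injective on $Q_r$. We first characterize the axis in terms of $B$ alone.

\begin{lemma}\label{lem:intrinsic}
The strength $|B|$ is constant on the axis. It is not constant on any arc of any other field line.
\end{lemma}

\begin{proof}
By \eqref{eq:G},
\begin{equation}\label{eq:mono}
 \Bigl(\log\frac{e^{Nx}}{A^2-C^2}\Bigr)'=N-\frac{G''}{G'}=\frac{2G(A^2+C^2)}{G'}\ne0\qquad\text{on }I.
\end{equation}
Thus, $|B|/f(\psi)$ is a strictly monotone function of $x$, and hence of $y_1$. Along a field line other than the axis, $y$ moves with nonzero speed on a circle about the origin. On every arc of such a line, $\psi$ is constant and $y_1$ is not.
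\end{proof}

\begin{proposition}\label{prop:stab}
The group $\Stab_\pm(\Omega,B)$ is dihedral of order $2N$ and preserves orientation. A Killing field that commutes with $B$ on a nonempty open subset of $\Omega$ is zero.
\end{proposition}

\begin{proof}
Let $\Phi\in\Stab_\pm(\Omega,B)$. By Lemma~\ref{lem:intrinsic}, $\Phi$ preserves the axis. It preserves arclength and curvature, so by \eqref{eq:kt} it acts on the axis by
\begin{equation}\label{eq:action}
 \varphi\longmapsto\pm\varphi+\frac{2\pi j}N,\qquad j\in\Z.
\end{equation}
These maps preserve the torsion in \eqref{eq:kt}. An isometry that reverses orientation changes the sign of the torsion, so $\Phi$ preserves orientation. A proper rigid motion is determined by its restriction to a curve that is not contained in a line. Hence, the stabilizer embeds in the dihedral group \eqref{eq:action}.

Conversely, consider the maps
\[
 (y,\varphi)\longmapsto\bigl(y,\varphi+2\pi/N\bigr),\qquad (y,\varphi)\longmapsto(\bar y,-\varphi).
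\]
The first preserves $\omega$ and $\eta$, and the second sends them to $-\omega$ and $\bar\eta$. Both preserve $x$, $\psi$ and the metric \eqref{eq:metric}. They therefore induce isometries of the connected set $\Omega$, and these are restrictions of Euclidean isometries. They send $B$ to $\pm B$ and generate all the maps \eqref{eq:action}.

Finally, let $V$ be a Killing field that commutes with $B$ on an open set. By analyticity, it commutes with $B$ on all of $\Omega$. Its flow for short times sends the axis to a field line of constant strength, and hence to itself. The induced shift of $\varphi$ preserves the curvature, so it is trivial. Thus, $V$ vanishes on the axis, which is not contained in a line, and $V=0$.
\end{proof}

\section{Embedded solid tori}\label{sec:embed}

It remains to find parameters for which there is an admissible interval and $X$ is injective.

\subsection{The axisymmetric solution}\label{ss:axi}

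We take
\begin{equation}\label{eq:param}
 a=2q,\qquad c=\frac{q\eps}2,
\end{equation}
and first consider $\eps=0$. We write
\[
 S=\sech qx,\qquad T=\tanh qx,\qquad e_R=(\cos q\varphi,\sin q\varphi,0),\qquad e_\phi=e_3\times e_R.
\]
The solution of Lemma~\ref{lem:ode} has $e^{-h}=1+\varrho^q$, and it is given by
\[
 A=qS,\qquad C=0,\qquad \Gamma=-qT.
\]
Direct differentiation shows that the frame of Lemma~\ref{lem:frame} is
\[
 t=Se_R-Te_3,\qquad n_1=-Te_R-Se_3,\qquad n_2=e_\phi.
\]
Replacing $a$ by $ae^s$ replaces $qx$ by $qx+s$ in these formulas. Therefore,
\begin{equation}\label{eq:zero}
 v=-T,\qquad Y=Se_\phi,\qquad G=-(n+qT),\qquad \sigma=-\frac T{n+qT}.
\end{equation}

The functions $A$, $\Gamma$ and $v$ are even in $\eps$. For small $\eps$, the function $v$ thus has a zero $x_*=O(\eps^2)$ that depends analytically on $\eps$. Using \eqref{eq:AC}, we find at this zero
\begin{equation}\label{eq:values}
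 \begin{aligned}
 A&=q+O(\eps^2),& C&=q\eps+O(\eps^3),\\
 G&=-n+O(\eps^2),& v'&=-q+O(\eps^2).
 \end{aligned}
\end{equation}
In particular, $x_*$ lies in an admissible interval.

\subsection{Proof of Theorem~\ref{thm:main}}

We take $q=1$ and $k=N-1$, so that $n\ge1$. At $\eps=0$, formulas \eqref{eq:X} and \eqref{eq:zero} give
\begin{equation}\label{eq:X0}
 X_0=nS\Bigl(\frac{e_\phi}{n+T}-\tau e_R\Bigr)+\tau(1+nT)\,e_3,\qquad
 D=-\frac{n(1+nT)}{(n+T)^2}.
\end{equation}
The interval $I_0=\{x:T>-1/n\}$ is admissible. The function $y_1=-e^{nx}T/(n+T)$ is decreasing on $I_0$, and evaluating it at the ends shows that its range is $(-\infty,r_N)$. Hence, $X_0$ is defined on $Q_r$ for every $r<r_N$.

We claim that $X_0$ is injective. Its height is $Z=\tau(1+nT)$, and its distance $R$ to the vertical axis satisfies
\begin{equation}\label{eq:R}
 R^2=n^2\,\frac{1-T^2}{(n+T)^2}+n^2Z^2\,\frac{1-T^2}{(1+nT)^2}.
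\end{equation}
The derivatives in $T$ of the two fractions are
\[
 -\frac{2(1+nT)}{(n+T)^3}\qquad\text{and}\qquad-\frac{2(n+T)}{(1+nT)^3},
\]
and both are negative on $I_0$. Thus, $(R,Z)$ determines $x$, and then $\tau$. A shift of $\varphi$ rotates $X_0$ about the vertical axis by the same angle. Since $R>0$, the point $X_0$ also determines $\varphi$. This proves the claim. It also shows that $(\Omega_0,B_0)$ is axisymmetric.

Now fix $r<r_N$. We choose an open interval $I$ with compact closure in $I_0$ such that $[-r,r]\subset y_1(I)$. This inclusion and the inequalities \eqref{eq:adm} persist for small $\eps$. By the implicit function theorem, $x$ is an analytic function of $(y_1,\eps)$, so $X_\eps$ is analytic in $(y,\varphi,\eps)$. Embeddings of the compact manifold $Q_r$ form an open set in the $C^1$ topology. Hence, $X_\eps$ is an embedding for $|\eps|<\eps_0$, and we define $B_\eps$ by \eqref{eq:B}.

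Properties (1) and (2) follow from Proposition~\ref{prop:qs}, and (3) follows from Proposition~\ref{prop:stab}. For (4), a similarity relating two members maps one axis to the other, by Lemma~\ref{lem:intrinsic}. It therefore preserves the ratio \eqref{eq:ratio}. By \eqref{eq:values}, this ratio is an analytic function of $\eps$ of the form $1+2\eps+O(\eps^2)$. It is strictly increasing after we decrease $\eps_0$. \qed

\begin{remark}
At $\eps=0$, the orbits of $u$ are coaxial circles. By isotopy, the other orbits of $u$ have linking number zero with the axis for all $|\eps|<\eps_0$, as asserted in the introduction.

For $N=2$ and $\eps=0$, we have $y=-\sinh x+iZ\cosh x$, and \eqref{eq:R} reads $R^2=e^{-2x}(1+Z^2)$. Hence,
\[
 1+\psi=\frac{(1+R^2+Z^2)^2}{4R^2},
\]
and $\pa\Omega_0$ is the torus $(R-\sqrt{1+r^2})^2+Z^2=r^2$. With $f=(1+\psi)^{-2}$, formula \eqref{eq:B} becomes the Hopf field
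\[
 B_0(X)=-4\,\frac{2(X\cdot e_3)X+2\,e_3\times X+(1-|X|^2)\,e_3}{(1+|X|^2)^3}.
\]
\end{remark}

\subsection{Torus knots}\label{ss:knots}

We prove Theorem~\ref{thm:far}(1). Since $X$ is a local diffeomorphism, it embeds $Q_r$ for small $r$ as soon as the axis is a simple curve. Properties (1)--(3) then follow from Propositions~\ref{prop:qs} and~\ref{prop:stab}. Thus, we only need to study the axis.

Let $2\le q<N$ be coprime, let $k=N-q$, and take the parameters \eqref{eq:param} with $\eps>0$ small. We put $\phi=q\varphi\in\R/2\pi q\Z$ and $M=N/q>1$. By \eqref{eq:axis}, \eqref{eq:kt} and \eqref{eq:values}, the axis has speed $1+O(\eps^2)$ in the parameter $\phi$, and
\begin{equation}\label{eq:ktknot}
 \kappa=1-\eps\cos M\phi+O(\eps^2),\qquad \tor=-\eps M\cos M\phi+O(\eps^2).
\end{equation}

Consider a curve $e_R+\eps(R_1e_R+S_1e_\phi+Z_1e_3)$ with $\pa_\phi S_1=-R_1$. Up to errors of size $O(\eps^2)$, it has unit speed, curvature $1-\eps(R_1+\pa_\phi^2R_1)$, and torsion $\eps(\pa_\phi Z_1+\pa_\phi^3Z_1)$. These agree with \eqref{eq:ktknot} if
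\[
 R_1=-\frac{\cos M\phi}{M^2-1},\qquad S_1=\frac{\sin M\phi}{M(M^2-1)},\qquad Z_1=\frac{\sin M\phi}{M^2-1}.
\]
Solutions of the Frenet equations depend in a Lipschitz way on their coefficients. After a rigid motion, the axis is therefore within $O(\eps^2)$ of this curve in $C^1$.

It follows that the axis can be parametrized by its azimuth $\widetilde\phi=\phi+O(\eps)\in\R/2\pi q\Z$, and that its other cylindrical coordinates are
\begin{equation}\label{eq:knot}
 (R-1,Z)=\frac\eps{M^2-1}\bigl(-\cos M\widetilde\phi,\ \sin M\widetilde\phi\bigr)+O(\eps^2).
\end{equation}
Without the error term, this is a $(q,N)$ torus knot. Since $q$ and $N$ are coprime, that knot meets each meridional half-plane in the vertices of a regular $q$-gon, whose mutual distances are comparable to $\eps$. For small $\eps$, multiplying the error term in \eqref{eq:knot} by a parameter in $[0,1]$ thus gives an isotopy through simple closed curves. The axis is therefore a $(q,N)$ torus knot. A reflection of the whole configuration gives the opposite chirality. \qed

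\subsection{The figure eight}\label{ss:eight}

We prove Theorem~\ref{thm:far}(2). We take $q=k=1$ and
\[
 a=e^\delta,\qquad c=e^{-\delta},
\]
with $\delta\ge0$ small. With $\rho=\delta+h$, we have $A=e^{x+\rho}$, $C=e^{x-\rho}$, $G=\rho'$ and $v=\pa_\delta\rho$. Moreover,
\[
 \rho''=-2e^{2x}\sinh2\rho,\qquad v''=-4e^{2x}\cosh(2\rho)\,v,
\]
and $(\rho,\rho',v,v')\to(\delta,0,1,0)$ as $x\to-\infty$. At $\delta=0$, we have $\rho=0$ and $v=J_0(2e^x)$, where $J_0$ is the Bessel function. Its first positive zero $j$ lies in $(\pi/2,\pi)$. We let $x_*$ be the first zero of $v$. It depends analytically on $\delta$, and $2e^{x_*}=j$ at $\delta=0$.

\smallskip\noindent\textit{Admissibility.}
Let $\delta>0$ and put $W=v\rho'-v'\rho$. Then $W\to0$ as $x\to-\infty$, and
\[
 W'=2e^{2x}v\,(2\rho\cosh2\rho-\sinh2\rho)>0
\]
as long as $v$ and $\rho$ are positive. On that half-line, $\rho/v$ is increasing, so $\rho$ cannot vanish before $v$ does. At $x_*$, we obtain $-v'\rho=W>0$. Hence, $\rho>0$ on $(-\infty,x_*]$. This gives $A>C$ there. It also gives $\rho''<0$, so $G<0$. Thus, $x_*$ lies in an admissible interval.

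\smallskip\noindent\textit{The limiting curve.}
The curve $\Lambda=Y(x_*,\cdot)$ is defined and depends analytically on $\delta$ up to $\delta=0$. At $\delta=0$, the forms \eqref{eq:hat} are $\widehat\alpha=2\,d\Re w$ and $\widehat\gamma=0$, so
\[
 t=\sin(2\Re w)\,e_1+\cos(2\Re w)\,e_3.
\]
By \eqref{eq:axis}, the limiting curve is, up to a translation, $v'(x_*)(p_1e_1+p_3e_3)$, where
\[
 p_1(\varphi)=\int_0^\varphi\sin(j\cos s)\,ds,\qquad p_3(\varphi)=\int_0^\varphi\cos(j\cos s)\,ds.
\]

Since $j<\pi$, the function $p_1$ is strictly increasing on $[-\pi/2,\pi/2]$, and $p_1(\pi-\varphi)=p_1(\varphi)$. A double point must therefore have parameters $\varphi$ and $\pi-\varphi$ with $|\varphi|<\pi/2$. Next, $p_3$ is odd and $p_3(\pi/2)=\frac\pi2J_0(j)=0$, so that $p_3(\pi-\varphi)=-p_3(\varphi)$. The integrand of $p_3$ changes sign exactly once on $(0,\pi/2)$, so $p_3$ has no zero in that interval. The only double point thus has parameters $0$ and $\pi$. It is transverse, since the tangents there are $\pm\sin j\,e_1+\cos j\,e_3$. The limiting curve is a figure eight.

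\smallskip\noindent\textit{Resolving the crossing.}
For small $\delta>0$, the projection of $\Lambda$ to the $(e_1,e_3)$-plane still has exactly one double point, by transversality. We locate it by integrating $dY$ along the real axis of the $w$-plane. On that line, $\widehat\alpha$ is real and $\widehat\gamma=0$, so $\Im\widehat E=e_2$ by \eqref{eq:frame}. From \eqref{eq:dY}, we then obtain $dY=2v\sinh\rho\;e_2\,dw$ on that line. Hence,
\[
 \Lambda(0)-\Lambda(\pi)=e_2\int_{-e^{x_*}}^{e^{x_*}}2v\sinh\rho\,dw,
\]
and the integral is positive. The points $\Lambda(0)$ and $\Lambda(\pi)$ are distinct and have the same projection. They account for the only crossing, so $\Lambda$ is a simple curve. It is unknotted, since it has a diagram with one crossing.

As in Section~\ref{ss:knots}, $X$ embeds $Q_r$ for small $r$, and properties (1)--(3) follow. Finally, the ratio \eqref{eq:ratio} equals $\coth\rho(x_*)$, which tends to infinity as $\delta\to0$. This completes the proof of Theorem~\ref{thm:far}. \qed

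\begin{remark}
For $q=k=1$, multiplying $a$ and $c$ by a common factor amounts to a translation in $x$. The deformations of the Hopf field and the figure eights are therefore the two ends of a single family, parametrized by $c/a\in(0,1)$. For every $\delta>0$, the function $v$ has a zero by comparison with $J_0(2e^x)$, and the proof of admissibility applies. Each member of the family is thus an immersed quasisymmetric tube. We have not determined whether all the intermediate members are embedded.
\end{remark}

\section{Guiding centers and force balance}\label{sec:gc}

\subsection{Proof of Corollary~\ref{cor:gc}}

We extend $u$ to the phase space $\Omega\times\R$ by letting it act trivially on $p$. By \eqref{eq:lie}, we have $\cL_uH=0$ and $\cL_u(p\,b^\flat)=0$. Cartan's formula and \eqref{eq:flux} then give
\[
 i_u\varpi=-e\,i_ui_B\vol+d(p\,u\cdot b)=dK,
\]
with $K$ as in \eqref{eq:K}. Thus, $K$ generates a flow that preserves $H$, and so $K$ is conserved. The form $dH\wedge dK$ is analytic and polynomial in $p$. Among its terms that contain $dp$, the one that is linear in $p$ is
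\[
 \frac{Ne}{4m}\,f(\psi)\,p\,dp\wedge d\psi.
\]
Hence, $dH$ and $dK$ are independent almost everywhere, which proves integrability.

Since $\mu\ge0$, an orbit satisfies $|p|\le\sqrt2\,|e|\ell$. If $c_0$ is small, then $\varpi$ is nondegenerate on the compact set where this inequality holds. Conservation of $K$ shows that $F(\psi)$ differs from its initial value by at most
\[
 \frac{8\sqrt2}N\,\ell\,\max_\Omega|u|.
\]
We divide by $\min f$ to obtain the bound $C_0\ell$ for the change in $\psi$. An orbit that starts in $\{\psi<r^2-C_0\ell\}$ therefore stays in a compact subset of the interior of the phase space, and it exists for all time. \qed

\subsection{Force balance}\label{ss:force}

We finally justify the statement that our fields do not satisfy \eqref{eq:mhs}. We use the known fact \cite{BKM} that $u\cdot B$ would then be constant along field lines, and we recall its proof. Suppose that $i_BdB^\flat=dP$. The left side is invariant under $u$, so $u\cdot\nabla P$ is constant. This constant is zero, because the orbits of $u$ are closed. Contracting $\cL_uB^\flat=0$ with $B$, we obtain
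\[
 B\cdot\nabla(u\cdot B)=u\cdot\nabla P=0.
\]

For our fields, \eqref{eq:dX} and \eqref{eq:B} give
\[
 u\cdot B=f(\psi)\,\frac{e^{Nx}G\sigma'}{G'}.
\]
If this were constant along field lines, the last factor would be constant near $x_*$. At $x_*$, we have $(G\sigma)''=-v''=0$ and $\sigma=0$, so $\sigma''/\sigma'=-2G'/G$. Together with \eqref{eq:mono}, this shows that the logarithmic derivative of the last factor at $x_*$ is
\begin{equation}\label{eq:obstruction}
 \frac{2G^2(A^2+C^2)-(G')^2}{GG'}.
\end{equation}
For the parameters \eqref{eq:param}, this equals $(N^2-2q^2)/N+O(\eps^2)$ by \eqref{eq:values}. It is nonzero for small $\eps$, since $N/q$ is rational. For the figure eights, $\rho=\delta J_0(2e^x)+O(\delta^2)$. Hence, $|G(x_*)|$ is comparable to $\delta$ while $G'(x_*)=O(\delta^2)$, and \eqref{eq:obstruction} is again nonzero for small $\delta$. In all cases, no choice of the profile $f$ produces a scalar-pressure equilibrium.

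\end{document}
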